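\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ul}{\underline{u}}
\newcommand{\ulo}{u^{\mathrm{lo}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

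\title[Stability of the sphere under SMCF]{Almost global stability of the round sphere under the skew mean curvature flow in $\R^{d+2}$: $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the skew mean curvature flow (SMCF) a round sphere $S^d\subset\R^{d+2}$ translates rigidly; it is the higher-dimensional vortex ring. We prove that it is almost globally stable in every dimension $d\ge2$. For every $N$, a Gevrey perturbation of small size $\ep$ stays smooth for $|t|\le\ep^{-N}$, and remains $O(\ep)$-close to a round sphere in any prescribed Sobolev norm. No symmetry is assumed, and there is no external parameter. We also prove that every other closed translating solution is nonlinearly unstable on the time scale $\log(1/\ep)$. The stability proof has two ingredients. The first is a family of modified energies, whose resonances are resolved by a gap principle for Pell equations and by Siegel's theorem. The second is a frequency barrier estimate for the linearized flow, whose exponential accuracy compensates for the derivatives lost in those energies.
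\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vortex filament in $\R^3$ moves, to leading order, by the binormal flow, which is completely integrable \cite{Has72}. The corresponding law for vortex membranes of any dimension is the skew mean curvature flow (SMCF). It appears in superfluids \cite{Jer02} and in ideal hydrodynamics \cite{Khe12}, and it is the Hamiltonian flow of the area for the Marsden--Weinstein symplectic form \cite{MW83,HV04}.

Let $M$ be an oriented $d$-manifold and let $F(t):M\to\R^{d+2}$ be immersions with mean curvature vector $\bH$. Let $J$ be the positive quarter turn of the normal plane. The SMCF is the equation
\begin{equation}\label{SMCF}
(\pa_tF)^\perp=J\bH,\qquad F(0)=F_0.
\end{equation}
For $d\ge2$ this is a quasilinear Schr\"odinger system.

Smooth solutions exist locally for closed $M$, by Song and Sun \cite{SS} and Song \cite{Song}. Huang and Tataru \cite{HT1,HT2,HT3} developed a low-regularity local theory for $M=\R^d$. The known long-time theory concerns perturbations of a plane. Global regularity was obtained by Li \cite{Li} and by Huang, Li and Tataru \cite{HLT}. It was brought to the critical Besov space by Lai, Shao, Zhang and Zhou \cite{LSZZ} for $d\ge5$, and by Shao, Zhang and Zhou \cite{SZZ} for $d\ge3$. In all these results waves disperse to infinity. On a closed membrane they cannot, and some products of spheres collapse in finite time \cite{KY}.

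The basic closed solution is the round sphere, which travels at constant speed. It is the solution for which Jerrard \cite{Jer02} derived \eqref{SMCF} from the Gross--Pitaevskii equation. By Almgren's inequality \cite{Alm86} it minimizes the area for given impulse, and both quantities are conserved. However, they control only one derivative of a perturbation, while scaling requires $d/2+1$. Since the equation for the perturbation has quadratic terms, the natural lifespan for data of size $\ep$ is only $\ep^{-1}$.

This places the problem in the long-time theory of Hamiltonian equations on compact manifolds. \emph{Almost global} existence means a lifespan $\ep^{-N}$ for every $N$. For almost every value of an external parameter, it is known for many semilinear equations \cite{BDGS07,BBGI}, for quasilinear Klein--Gordon equations on spheres \cite{Del15}, and for quasilinear Schr\"odinger and water wave equations in one dimension \cite{FI21,BD18,BMM}. For quasilinear equations with superlinear dispersion in higher dimensions, the lifespans in the literature known to us are small fixed powers of $\ep^{-1}$; see \cite{FGI,FIM,FMM}, and \cite{CGIS} for an instability result.

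The main result of this paper is the almost global stability of the sphere for all $d\ge2$, stated precisely in Theorem~\ref{thm:main}. Let $\iota$ be the standard embedding of $S^d$. If $F_0-\iota$ has size $\ep\ll1$ in a Gevrey class of any order, then the solution is a graph $u(t)$ over a moving round sphere, and
\[
\sup_{|t|\le\ep^{-N}}\|u(t)\|_{H^s}\lesssim\ep\qquad\text{for any prescribed }N\text{ and }s.
\]
Moreover, the energy in each degree of spherical harmonics, with finitely many exceptions, is conserved up to $O(\ep^3)$. Thus no cascade of energy to small scales takes place during this time. Theorem~\ref{thm:unstable} shows that all other closed translating solutions are unstable. Together the two theorems decide the stability, on polynomial time scales and for Gevrey perturbations, of every closed translating membrane.

The stability proof rests on two ideas. The first is arithmetic. The linear frequencies at the sphere are
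\[
\omega_\ell=\sqrt{(\ell-1)\ell(\ell+d-1)(\ell+d)},\qquad\ell\ge2.
\]
There is no parameter to adjust, and exact resonances occur: for $d=2$ one has $\omega_{1681}=2378\,\omega_{34}$. We show that at each order only finitely many degrees take part in nontrivial resonances. A formal Birkhoff normal form, as in \cite{BDGS07}, then produces energies that are conserved to high order in $\ep$ but lose derivatives. That resonances near a sphere pose a Diophantine problem was pointed out by C.~Shao \cite{CShao} for capillary drops.

The second idea removes this loss. At frequency $K$ the perturbation of the metric has size $\ep K^2$, while the spectral gaps have size $K$. We average over the periodic geodesic flow, following Weinstein \cite{Wei77} and its time-dependent versions for lower-order perturbations \cite{BGMR,BL}. The remainder is still of second order, so averaging is useful only up to frequencies polynomial in $1/\ep$. Beyond them, the only available bound allows exponential growth in time. We therefore prove that the wave which reaches these frequencies is \emph{exponentially} small. For this the averaging is performed in an algebra of analytic operators, where it turns each dyadic band into a barrier. Frequency localization of this kind was used for linear equations with bounded potentials in \cite{Bou99,Wan08}. Applied to the nonlinear flow, the barrier gives, schematically,
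\[
\|u_{>\Gamma K}\|\le\ep^{-C}\|u_{>K}\|^2+\dots
\]
with a fixed constant $\Gamma$. After $O(\log(1/\ep))$ iterations the tail is smaller than $\exp(-\ep^{-N-1})$, and exponential growth up to time $\ep^{-N}$ is harmless.

The Gevrey hypothesis is needed in this last step. We do not know whether the theorem holds for Sobolev data, where the mechanism of Fermi acceleration \cite{GT08} may act on the very high frequencies. We make no claim about infinite times.

The plan of the paper is the following. Section~2 derives the equations and states the theorems. Section~3 contains the notation and the operator calculus. Section~4 states the two a priori estimates and sets up the bootstrap, and Sections~5 and~6 prove these estimates. Section~7 contains the nonlinear iteration, and Section~8 completes the proofs.

\section{The Hamiltonian equations and the moving frame}

Write $\R^{d+2}=\R^{d+1}\times\R$, $e=(0,1)$ and $\iota(x)=(x,0)$. We orient $S^d$ so that $J\iota=-e$. Then $\iota+tb_0$, with $b_0=(0,d)$, solves \eqref{SMCF}. Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$, on which $-\Delta=\mu_\ell:=\ell(\ell+d-1)$. We fix $s_0=d+4$.

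\subsection{Hamiltonian structure}
For vector fields $V,W$ along an immersion $F$ of a closed manifold, set
\[
\Omega(V,W)=\int\langle JV^\perp,W\rangle\,d\mu=\int\det(\pa_1F,\dots,\pa_dF,V,W).
\]
If $\mathcal A$ denotes the area, \eqref{SMCF} says that $\Omega(\pa_tF,W)=\delta\mathcal A(W)$ for all $W$. The impulse $\mathcal P\in\R^{d+2}$ is defined by $b\cdot\mathcal P=\frac1{d+1}\Omega(b,F)$ for constant vectors $b$. By Stokes' theorem it is invariant under translations, and
\begin{equation}\label{dP}
\delta(b\cdot\mathcal P)(W)=\Omega(b,W).
\end{equation}
Since translations preserve the area, $\mathcal P$ is conserved. It is equivariant under rotations and homogeneous of degree $d+1$.

We consider graphs over the sphere,
\begin{equation}\label{graph}
F=c+(r(x)x,z(x)),\qquad q=\frac{r^{d+1}-1}{d+1},\qquad u=(q,z).
\end{equation}
For two variations $(q',z')$ and $(q'',z'')$ one finds $\Omega=\int_{S^d}(z'q''-q'z'')$. Put $D_\alpha=\nabla x_\alpha\cdot\nabla$ for $1\le\alpha\le d+1$, so that $D_\alpha^*=-D_\alpha+d\,x_\alpha$. Put also $D_0=\Id$ and $\bD u=(D_\alpha u)_{0\le\alpha\le d+1}$. Modulo tangent vectors, translation along the $\alpha$-th axis is the variation $r'=x_\alpha-r^{-1}D_\alpha r$, $z'=-r^{-1}D_\alpha z$. With \eqref{dP} this gives
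\[
\mathcal P_\alpha=-\frac1d\int r^dD_\alpha z\quad(1\le\alpha\le d+1),\qquad \mathcal P_{d+2}=\frac{|S^d|}{d+1}+\int q.
\]
Also
\[
\mathcal A=\int r^{d-2}\big((r^2+|\nabla r|^2)(r^2+|\nabla z|^2)-(\nabla r\cdot\nabla z)^2\big)^{1/2}.
\]
Thus $\mathcal A-b\cdot\mathcal P=\int f(b,\bD u)$, where $f$ is real analytic near $(b_0,0)$ and affine in $b$. If $b=\dot c(t)$, the flow becomes
\begin{equation}\label{eq_u}
\pa_tu=X_b(u):=\JJ\,\nabla(\mathcal A-b\cdot\mathcal P)(u)=\JJ\sum_\alpha D_\alpha^*f_\alpha(b,\bD u),\qquad \JJ=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
Subscripts on $f$ denote derivatives with respect to $D_\alpha u\in\R^2$. The linearization of $X_b$ at $u$ is $\JJ Q_b(u)$, where
\begin{equation}\label{def_Q}
Q_b(u)=\sum_{\alpha,\beta}D_\alpha^*f_{\alpha\beta}(b,\bD u)D_\beta,\qquad f_{\alpha\beta}=f_{\beta\alpha}^T .
\end{equation}
From $r^d=1+dq-\frac d2q^2+O(q^3)$ we get $X_{b_0}(0)=0$ and
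\[
Q_0:=Q_{b_0}(0)=\operatorname{diag}(-\Delta-d,-\Delta).
\]
The frequencies and the energies of the linear modes are therefore
\[
\omega_\ell=\sqrt{\mu_\ell(\mu_\ell-d)},\qquad E_\ell=\tfrac12(\mu_\ell-d)\|\Pi_\ell q\|_{L^2}^2+\tfrac12\mu_\ell\|\Pi_\ell z\|_{L^2}^2,\qquad\ell\ge2.
\]

\subsection{Removing the symmetries}
We call a solution near the sphere \emph{normalized} if $\mathcal P(F)=\mathcal P(\iota)$ and the center $c(t)$ in \eqref{graph} is chosen so that
\begin{equation}\label{center}
\Pi_1q=0,\qquad\Pi_0z=0.
\end{equation}
The first condition is arranged once and for all by a rotation and a rescaling. Condition \eqref{center} determines a smooth $c(t)$ by the implicit function theorem.

\begin{lemma}\label{lem:reduce}
For a normalized solution with $u$ small in $H^{s_0}$, put $v=\sum_{\ell\ge2}\Pi_\ell u$. Then $\dot c=b(u)$ and $u=v+(0,a(v)\cdot x)$, where $a$ and $b$ are smooth near $0\in H^{s_0}$ and
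\[
|a(v)|+|b(u)-b_0|\lesssim\|v\|_{H^{s_0}}^2.
\]
Moreover $\pa_tv=\JJ\nabla\cH(v)$, where $\cH=\sum_{\ell\ge2}E_\ell+O(\|v\|^3_{H^{s_0}})$ is smooth and $SO(d+1)$-invariant. For $k\ge s_0$, the map $\nabla\cH:H^{k+2}\to H^k$ is smooth near $0$.
\end{lemma}
\begin{proof}
The condition on $\mathcal P_{d+2}$ gives $\Pi_0q=0$. The conditions
\[
0=\mathcal P_\alpha=-\int x_\alpha z-\frac1d\int(r^d-1)D_\alpha z
\]
form an invertible linear system for $\Pi_1z=a\cdot x$, with quadratic right-hand side. Differentiating \eqref{center} gives a linear system for $b$. It is invertible because $X_b(0)=(-\sum_{\alpha\le d+1}b_\alpha x_\alpha,\ d-b_{d+2})$. As $Q_0$ commutes with each $\Pi_\ell$, the deviation $b-b_0$ is quadratic in $v$.

Set $\cH(v)=\mathcal A(u)-\mathcal A(0)$. The impulse does not depend on $v$, and the equation for $b$ includes $\Pi_1\pa_z(\mathcal A-b\cdot\mathcal P)=0$. Hence $\nabla\cH(v)=\sum_{\ell\ge2}\Pi_\ell\nabla(\mathcal A-b\cdot\mathcal P)(u)$ with $b=b(u)$. The remaining claims follow.
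\end{proof}

\subsection{The main results}
For $\theta,R\ge1$ we use the Gevrey norm
\[
\|G\|_{\theta,R}=\sup_{k\ge0}R^{-k}(k!)^{-\theta}\|\nabla^kG\|_{L^\infty(S^d)}.
\]

\begin{theorem}[Almost global stability of the sphere]\label{thm:main}
Let $d\ge2$, let $\theta,R\ge1$, and let $N,s\ge1$ be integers. There exist $\ep_0,C>0$ such that, if
\[
\|F_0-\iota\|_{\theta,R}\le\ep\le\ep_0,
\]
then \eqref{SMCF} has a smooth solution for $|t|\le\ep^{-N}$, unique up to reparametrization. After a fixed rotation and parabolic rescaling, both within $C\ep$ of the identity, it has the form \eqref{graph}, and for $|t|\le\ep^{-N}$
\begin{equation}\label{main1}
\|u(t)\|_{H^s}\le C\ep,\qquad|\dot c(t)-b_0|\le C\ep^2.
\end{equation}
Furthermore, for some $\ell_0$ depending only on $d$ and $N$,
\begin{equation}\label{main2}
\sum_{\ell>\ell_0}\ell^{2s}|E_\ell(t)-E_\ell(0)|\le C\ep^3.
\end{equation}
\end{theorem}

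An immersion $F_*$ is a \emph{translator} if $F_*+tb$ solves \eqref{SMCF} for some $b\in\R^{d+2}$. We recall in Section~\ref{sec:unstable} that closed translators are exactly the hypersurfaces of constant mean curvature in a hyperplane. There are many besides the sphere \cite{Hsi82,Wen86}. All of them satisfy $\nabla^\perp\bH=0$, and for the solutions of Theorem~\ref{thm:main} we have $\|\nabla^\perp\bH\|_{H^{d+1}}\lesssim\ep$.

\begin{theorem}[Instability of all other translators]\label{thm:unstable}
Let $d\ge2$ and let $F_*$ be a closed connected translator which is not a round sphere. There are $c,C>0$ and a real analytic family of immersions $F_0^\ep$, with $F^0_0=F_*$, having the following property. For every small $\ep>0$ the solution with data $F_0^\ep$ is smooth up to a time $t_\ep\le C\log(1/\ep)$ at which $\|\nabla^\perp\bH\|_{H^{d+1}}\ge c$.
\end{theorem}

\begin{remark}[Normalized initial data]\label{rem:data}
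In Theorem~\ref{thm:main}, the normalizing rotation, dilation and translation are $O(\ep)$-close to the identity. The graph function $u_0$ is then obtained by composing with the inverse of a diffeomorphism of $S^d$ close to the identity. The inverse function theorem in Gevrey classes \cite{Kom79} gives $\|u_0\|_{\theta,R'}\le C$, uniformly in $\ep$. Hence, for every $k$,
\begin{equation}\label{data}
\|u_0\|_{H^k}\le C_k\ep,\qquad\Big\|\sum_{\ell\ge K}\Pi_\ell u_0\Big\|_{H^k}\le C_ke^{-cK^{1/\theta}}.
\end{equation}
The reflection $z\mapsto-z$ reverses time, and the rescaling of time is absorbed by increasing $N$. It therefore suffices to treat normalized solutions satisfying \eqref{data}, for $t\ge0$.
\end{remark}

\section{Notations and Preliminaries}

\subsection{Notations}
\begin{enumerate}
\item $\|\cdot\|$ is the $L^2$ norm, or the operator norm on $L^2$. For a set $I$, $\Pi_I=\sum_{\ell\in I}\Pi_\ell$. The meaning of $\Pi_{\le K}$, $\Pi_{>K}$ is similar.
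\item We put $\nu=\frac{d-1}2$, $\lambda_\ell=\ell+\nu$, $\Lambda=\sum\lambda_\ell\Pi_\ell$ and $h=\Lambda^{-1}$. Thus $-\Delta=\Lambda^2-\nu^2$ and $\|h\|\le2$. We use $\|w\|_{H^k}=\|\Lambda^kw\|$.
\item The blocks of an operator are $B_{\ell\ell'}=\Pi_\ell B\Pi_{\ell'}$. We write $\ad_AB=[A,B]$. Operators act on complex-valued functions.
\item A \emph{weight of slope} $\gamma\le1$ is a bounded real sequence $\phi$ with $|\phi(\ell+1)-\phi(\ell)|\le\gamma$. We identify it with $\sum\phi(\ell)\Pi_\ell$ and put $B^\phi=e^\phi Be^{-\phi}$. If $\|B^\phi\|\le C$ for all weights of slope $\gamma$, then $\|B_{\ell\ell'}\|\le Ce^{-\gamma|\ell-\ell'|}$.
\end{enumerate}

\subsection{Energy bounds}
We use two results of Song \cite[Theorem 1.1 and Section 2.3]{Song}. Let $\II$ be the second fundamental form. First, a smooth closed immersion generates a unique smooth solution. Its lifespan is bounded below in terms of the area, $\|\bH\|_{L^p}$ for some $p\in(d,d+1)$, and $\|\II\|_{H^{[d/2]+1}}$. Second,
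\[
\frac d{dt}\|\nabla^k\II\|^2\le C_k\|\II\|_{L^\infty}^2\|\nabla^k\II\|^2.
\]
For a graph which is small in $C^2$, the Moser inequalities give $\|u\|_{H^{k+2}}\le C_k(1+\|\II\|_{H^k})$. Consequently the solution can be continued as long as $u$ remains small in $H^{s_0}$. For data \eqref{data} it then obeys
\begin{equation}\label{crude}
\|u(t)\|_{H^k}\le C_ke^{C_kt}\qquad\text{for all }k.
\end{equation}

We also need a linear estimate, valid on any closed manifold.

\begin{lemma}\label{lem:H1}
Let $Q(t)$ be a real symmetric second-order operator on $\R^2$-valued functions. Assume that $Q$ and $\pa_tQ$ are uniformly bounded as forms on $H^1$, and that $\langle Qw,w\rangle\ge c\|w\|_{H^1}^2-C\|w\|^2$. Let $\Pi$ be the identity or $\Pi_{>K}$. If $w=\Pi w$ is smooth and $\pa_tw=\Pi\JJ Qw+G$, then
\[
\|w(t)\|_{H^1}\le C_0e^{C_0t}\|w(0)\|_{H^1}+C_0\int_0^te^{C_0(t-\tau)}\|G(\tau)\|_{H^1}d\tau,
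\]
where $C_0$ depends only on the assumed bounds.
\end{lemma}
\begin{proof}
Differentiate $\langle Qw,w\rangle+C\|w\|^2$. The only term not controlled by $H^1$ norms is $2\langle\Pi Qw,\JJ\Pi Qw\rangle$, and it vanishes.
\end{proof}

\subsection{An algebra of analytic operators}
Multiplication by $x_\alpha$ is the sum of a part $x_\alpha^+$ which raises the degree by one and a part $x_\alpha^-$ which lowers it by one. Put $y_\alpha=\ii[\Lambda,x_\alpha]=\ii(x_\alpha^+-x_\alpha^-)$. Then
\begin{equation}\label{xy}
e^{\ii\tau\Lambda}x_\alpha e^{-\ii\tau\Lambda}=x_\alpha\cos\tau+y_\alpha\sin\tau,\qquad D_\alpha=\ii\Lambda y_\alpha+\tfrac{d+1}2x_\alpha.
\end{equation}
The second identity follows by comparing $[\Lambda^2,x_\alpha]=-2\ii\Lambda y_\alpha-x_\alpha$ with $[-\Delta,x_\alpha]=-2D_\alpha+d\,x_\alpha$.

Let $\mathscr Y$ be the real space of self-adjoint operators
\[
Y=\xi\cdot x+\xi'\cdot y+\tau h,\qquad |Y|:=3(|\xi|^2+|\xi'|^2+\tau^2)^{1/2}\ge\|Y\|.
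\]
We have $\ii[\Lambda,\mathscr Y]\subset\mathscr Y$. By \eqref{xy} and $[D_\alpha,x_\beta]=\delta_{\alpha\beta}-x_\alpha x_\beta$,
\[
[x_\alpha,x_\beta]=[y_\alpha,y_\beta]=0,\quad\Lambda[y_\alpha,x_\beta]=\ii(x_\alpha x_\beta+y_\beta y_\alpha-\delta_{\alpha\beta}),\quad\Lambda[h,Y]=-[\Lambda,Y]h.
\]
Hence
\begin{equation}\label{closed}
\Lambda[Y,Y']\text{ is a polynomial in }x,y,h\text{ for all }Y,Y'\in\mathscr Y.
\end{equation}

A \emph{letter} is either an operator $e^{\ii Y}$, of length $|Y|$, or an operator $Y$ with $|Y|\le1$, of length $1$. A \emph{word} $\mathsf w$ is a finite product of letters, and $|\mathsf w|$ is the sum of their lengths. For $0<\rho\le1$ let $\mathscr B_\rho$ be the closure, in the weak operator topology, of the absolutely convex hull of all $e^{-\rho|\mathsf w|}\mathsf w$. Let $\|\cdot\|_\rho$ be the norm with unit ball $\mathscr B_\rho$.

The set $\mathscr B_\rho$ is weakly compact and closed under products. So $\|\cdot\|_\rho$ is a Banach algebra norm, and it satisfies the triangle inequality for weak integrals. It increases with $\rho$, and by \eqref{xy} it is invariant under conjugation by $e^{\ii\tau\Lambda}$. For $k\in\mathbb Z$, operators of \emph{order} $k$ are measured by
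\[
\|B\|_{k,\rho}=\|h^kB\|_\rho.
\]
For a $2\times2$ matrix of operators we add the norms of the entries. By \eqref{xy}, $D_\alpha$ has order one.

\begin{lemma}\label{lem:words}
\textup{(i)} For weights of slope at most $\rho/2$ we have $\|B^\phi\|\le\|B\|_\rho$. In particular $\|B_{\ell\ell'}\|\le e^{-\rho|\ell-\ell'|/2}\|B\|_\rho$, and $B$ is bounded on every Sobolev space if $\|B\|_\rho<\infty$.

\textup{(ii)} Let $A$ be a scalar operator of finite order with $\|[A,Y]\|_\rho\le\kappa|Y|$ for all $Y\in\mathscr Y$. Then $\|[A,B]\|_\rho\le\kappa\delta^{-1}\|B\|_{\rho+\delta}$ for $0<\delta\le1-\rho$.
\end{lemma}
\begin{proof}
By convexity and weak closure it suffices to treat words. Since $x_\alpha^\pm$ shift the degree by one, $\|Y^\phi-Y\|\le2\gamma|Y|$ for weights of slope $\gamma$. As $Y$ is self-adjoint, $\|(e^{\ii Y})^\phi\|\le e^{2\gamma|Y|}$. Thus $\|\mathsf w^\phi\|\le e^{2\gamma|\mathsf w|}$, which gives (i).

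For (ii) use the Leibniz rule and $[A,e^{\ii Y}]=\ii\int_0^1e^{\ii\tau Y}[A,Y]e^{\ii(1-\tau)Y}d\tau$. They give
\[
\|[A,\mathsf w]\|_\rho\le\kappa|\mathsf w|e^{\rho|\mathsf w|}\le\kappa\delta^{-1}e^{(\rho+\delta)|\mathsf w|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:calc}
For $0<\rho\le\frac12$ and scalar operators $B,B'$,
\[
\|BB'\|_{k+k',\rho}+\|[B,B']\|_{k+k'-1,\rho}\le C\rho^{-C}\|B\|_{k,2\rho}\|B'\|_{k',2\rho},
\]
where $C$ depends only on $d,k,k'$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:words}(ii) a bounded number of times, with $\delta$ a fixed fraction of $\rho$. Let $B,B'$ first have order zero.

Taking $A=\Lambda$ shows that $[\Lambda,B]$ has order zero. Therefore $[\Lambda^k,B]$ has order $k-1$ for all $k\in\mathbb Z$, and the product estimate follows. By \eqref{closed} we may next take $A=\Lambda Y$. Thus $\Lambda[Y,B]=[\Lambda Y,B]-[\Lambda,B]Y$ has order zero, with norm proportional to $|Y|$. Then $[\Lambda B,Y]=\Lambda[B,Y]+[\Lambda,Y]B$ shows that we may take $A=\Lambda B$. So $\Lambda[B,B']=[\Lambda B,B']-[\Lambda,B']B$ has order zero. General orders follow from the Leibniz rule.
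\end{proof}

A \emph{generator} is a matrix $A=A_1\Id+A_0$, where $A_1$ is a scalar skew-symmetric operator. Its size is $\|A\|_{\mathrm{gen},\rho}=\|A_1\|_{1,\rho}+\|A_0\|_{0,\rho}$. If this is finite, then $A+A^*$ and $\Lambda^kA\Lambda^{-k}-A$ are bounded. By the usual energy argument, $A$ generates a strongly continuous group on every $H^k$. The next lemma is an analytic version of Egorov's theorem.

\begin{lemma}\label{lem:egorov}
For $k\in\mathbb Z$ there is $C=C(d,k)$ with the following property. If $0<\rho\le\frac12$ and $\kappa:=C\rho^{-C}\|A\|_{\mathrm{gen},2\rho}\le\frac12$, then $\|e^{\pm A}\|\le2$, and for every matrix $B$ and every $n\ge0$
\[
\Big\|e^ABe^{-A}-\sum_{j<n}\frac{\ad_A^jB}{j!}\Big\|_{k,\rho/2}\le2\kappa^n\|B\|_{k,\rho}.
\]
\end{lemma}
\begin{proof}
The first claim holds because $A_1$ is skew and $\|A_0\|\le\frac12$. Write $B=\Lambda^kB_0$, so that
\[
h^k[A,B]=h^k[A,\Lambda^k]B_0+[A_0,B_0]+[A_1,B_0].
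\]
By Lemma~\ref{lem:calc}, $h^k[A,\Lambda^k]$ and $[A_1,Y]$ have order zero at radius $\rho$. Apply Lemma~\ref{lem:words}(ii) to the last term and the algebra property to the others. For $C$ large this gives
\[
\|[A,B]\|_{k,\rho'}\le\frac{\kappa\rho}{2e\delta}\|B\|_{k,\rho'+\delta},\qquad\rho'+\delta\le\rho.
\]
Iterating $j$ times with $\delta=\rho/(2j)$ yields $\|\ad_A^jB\|_{k,\rho/2}\le j!\,\kappa^j\|B\|_{k,\rho}$. So the Lie series converges. The Taylor remainder of $\tau\mapsto e^{\tau A}Be^{-\tau A}$ tends to zero as an operator $H^k\to L^2$, which identifies the sum.
\end{proof}

\subsection{Multiplication operators}
For $0<\sigma\le1$ and a function $g$ on $S^d$, put
\[
|g|_\sigma=\inf\Big\{\int_{\R^{d+1}} e^{\sigma|\xi|}d|\mu|(\xi):\ g(x)=\int_{\R^{d+1}} e^{\ii\xi\cdot x}d\mu(\xi)\text{ on }S^d\Big\}.
\]
This is a Banach algebra norm, so analytic functions act smoothly on its small balls. Since $e^{\ii\xi\cdot x}$ is a letter of length $3|\xi|$,
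\begin{equation}\label{mult}
\|g\|_{\sigma/3}\le|g|_\sigma,\qquad\|g_{\ell\ell'}\|\le e^{-\sigma|\ell-\ell'|/6}|g|_\sigma,\qquad\|\Pi_\ell g\|_{L^2}\le Ce^{-\sigma\ell/6}|g|_\sigma .
\end{equation}
In the first two bounds $g$ is viewed as an operator. The third is the case $\ell'=0$ of the second.

\begin{lemma}\label{lem:band}
If $g=\Pi_{\le K}g$, then $|\bD g|_\sigma\le C(d)e^{\sigma K}\|g\|_{H^{s_0}}$.
\end{lemma}
\begin{proof}
For a harmonic $g$ of degree $\ell$, the Funk--Hecke formula gives
\[
\int_{S^d}e^{\ii\lambda_\ell\xi\cdot x}g(\xi)\,d\xi=(2\pi)^{\frac{d+1}2}\ii^\ell\lambda_\ell^{-\nu}J_{\lambda_\ell}(\lambda_\ell)\,g(x).
\]
The Bessel function satisfies $J_\lambda(\lambda)\ge c\lambda^{-1/3}$ for $\lambda\ge\frac12$; see \cite[\S8.2 and \S15.3]{Wat}. So $|g|_\sigma\le C\lambda_\ell^{d/2}e^{\sigma\ell}\|g\|$. Now sum over $\ell$, using that $D_\alpha$ has order one and changes the degree by at most one.
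\end{proof}

\section{Formulation of the bootstrap argument}

\subsection{Two a priori estimates}
The first estimate is a conservation law with a loss of $m$ derivatives. It is essential that $m$ does not depend on $s$.

\begin{proposition}\label{prop:energy}
For each $N$ there are integers $m\ge1$ and $\ell_0\ge2$, depending only on $d$ and $N$, with the following property. Let $s\ge s_0$, and let $\fm(\ell)$ be a real sequence which is constant for $2\le\ell\le\ell_0$ and satisfies $|\fm(\ell)|\le\lambda_\ell^{2s-2}$. Put $E_\fm=\sum_{\ell\ge2}\fm(\ell)E_\ell$. If a normalized solution satisfies $\|v\|_{H^{s+m}}\le\delta\le\delta_s$ on $[0,t]$, then
\[
|E_\fm(t)-E_\fm(0)|\le C_s(\delta^3+t\,\delta^{2N+3}).
\]
Here $\delta_s>0$ and $C_s$ do not depend on $\fm$.
\end{proposition}

The second estimate is the frequency barrier. It bounds a linear wave in a band of frequencies, and the size of the wave outside the band enters only through an exponentially small factor. It is essential that the rate
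\[
c_1:=(320\sqrt{d+1})^{-1}
\]
does not depend on the order $n$ of the averaging.

\begin{proposition}\label{prop:barrier}
For each integer $n\ge2$ there is an integer $C_n=C(d,n)$ with the following property. Let $L\ge C_n$, $0<\eta\le L^{-C_n}$, $0<\sigma\le L^{-2}$, $T\ge1$ and $1\le K\le K'$ satisfy
\begin{equation}\label{H0}
L^{C_n}\sigma^{-2}T\,(\eta^nK'^2+K^{-n})\le1.
\end{equation}
Let $b(t)$, $\ul(t)$ and $\ulo(t)=\Pi_{\le L}\ulo(t)$ be real and smooth on $[0,T']$, where $T'\le T$, and assume that
\begin{equation}\label{H1}
\sum_{j\le C_n}\big(\|\pa_t^j\ulo\|_{H^{s_0}}+|\pa_t^j(b-b_0)|\big)\le\eta,\qquad|\bD(\ul-\ulo)|_\sigma\le\eta^n.
\end{equation}
Then every smooth solution of $\pa_tw=\JJ Q_b(\ul)w+g$ on $[0,T']$ satisfies
\[
\sup_t\|\Pi_{[K,K']}w\|\le C_nK'T\sup_t\Big(\|\Pi_{\ge K/8}w(0)\|+\|\Pi_{\ge K/8}g\|+e^{-c_1\sigma K}(\|w\|+\|g\|)\Big).
\]
\end{proposition}

\subsection{Parameters and bootstrap assumptions}\label{sec:param}
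Fix $d,\theta,R,N$, and take $m$ from Proposition~\ref{prop:energy}. The remaining parameters are chosen in the following order.
\begin{enumerate}
\item Let $\Gamma=\max\{8/c_1,(3/2)^\theta\}$, $K_0=\ep^{-1/(16m)}$ and $K_j=\Gamma^jK_0$.
\item Let $j_*$ be the least integer with $(3/2)^{j_*}\ge\ep^{-N-1}$, and let $K_*=2K_{j_*+1}$. For small $\ep$ we have $K_*\le\ep^{-N_*}$, where $N_*=1+3(N+1)\log\Gamma$.
\item Fix an integer $n\ge16m\big(N+(s_0+5)N_*+1\big)$, and put
\[
\vartheta_j=2n\,(3/2)^j\log(1/\ep),\qquad\sigma_j=\frac{\vartheta_j}{4K_j}.
\]
\item Let $\eta=\ep^{1/2}$ and $L=\ep^{-a}$, where $a=\min\{1/(2C_n),1/(48m)\}$.
\item Let $s$ be any integer with $s\ge s_0+2C_n$ and $a(s-s_0)\ge2n$.
\item Finally, $\ep$ is small in terms of $d,\theta,R,N,s$.
\end{enumerate}
The sequence $\sigma_j$ decreases, and $K_*^{-1}\le\sigma_j\le L^{-2}$ for $0\le j\le j_*$. Since $K_j^{1/\theta}/\vartheta_j\ge K_0^{1/\theta}/\vartheta_0\to\infty$ as $\ep\to0$, \eqref{data} gives
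\begin{equation}\label{data2}
\|\Pi_{\ge K_j}u_0\|_{H^{s+m}}\le e^{-2\vartheta_j},\qquad0\le j\le j_*.
\end{equation}

On an interval $[0,T']$ with $T'\le T:=\ep^{-N}$ we make two bootstrap assumptions.
\begin{enumerate}
\item Sobolev bound:
\begin{equation}\label{BA1}\tag{BA1}
\|u(t)\|_{H^s}\le\ep^{7/8}.
\end{equation}
\item Exponential bound for the far tail:
\begin{equation}\label{BA2}\tag{BA2}
\|\Pi_{>K_*}u(t)\|_{H^{s+m}}\le\tfrac12e^{-\vartheta_{j_*}}.
\end{equation}
\end{enumerate}
Both hold strictly at $t=0$, and \eqref{BA1} allows the solution to be continued. Our task is to improve both.

\section{Arithmetic structure of the frequencies and modified energies}

\subsection{Resonances}
\begin{lemma}\label{lem:arith}
For each $k$ there are $c>0$ and $\ell_0$ with the following property. Let $\Theta=\sum_{j=1}^k\varsigma_j\omega_{\ell_j}$, where $\varsigma_j=\pm1$ and $\ell_j\ge2$.

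\textup{(i)} If $\Theta\ne0$, then $|\Theta|\ge c(\max_j\ell_j)^{-2^{k+1}}$.

\textup{(ii)} If $\Theta=0$, then $n_\ell:=\sum_{j:\,\ell_j=\ell}\varsigma_j$ vanishes for every $\ell>\ell_0$.
\end{lemma}
\begin{proof}
Each $\omega_\ell^2$ is an integer. So $\Theta$ is an algebraic integer with at most $2^k$ conjugates, each of size $O(\max\ell_j^2)$. If $\Theta\neq0$, their product is a nonzero integer. This proves (i).

For (ii), write $\omega_\ell=p_\ell\sqrt{\mathsf d_\ell}$, with $p_\ell$ a positive integer and $\mathsf d_\ell$ squarefree. Let $\ell$ be the largest index with $n_\ell\ne0$, and put $\mathsf d=\mathsf d_\ell$. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$ \cite{Bes40}. Hence $\sum_{\mathsf d_{\ell'}=\mathsf d}n_{\ell'}p_{\ell'}=0$. As $\omega_\ell$ is increasing, there is $\ell'<\ell$ with $\mathsf d_{\ell'}=\mathsf d$ and $p/k\le p'<p$, where $p=p_\ell$ and $p'=p_{\ell'}$.

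The positive integers $o=2\mu_\ell-d$ and $o'=2\mu_{\ell'}-d$ solve the Pell equation
\[
o^2-4\mathsf d\,p^2=o'^2-4\mathsf d\,p'^2=d^2.
\]
Therefore $(o'p)^2-(op')^2=d^2(p^2-p'^2)>0$, and
\[
1\le o'p-op'\le\frac{d^2p}{o'}\le\frac{d^2p}{2\sqrt{\mathsf d}\,p'}\le\frac{d^2k}{2\sqrt{\mathsf d}}.
\]
So $\mathsf d\le d^4k^2/4$. Siegel's theorem \cite{Sie26} states that $y^2=P(x)$ has finitely many integer solutions if $P\in\mathbb Z[x]$ has simple roots and degree at least three. We apply it, for each of these finitely many $\mathsf d$, to
\[
(\mathsf d\,p)^2=\mathsf d\,(\ell-1)\ell(\ell+d-1)(\ell+d).
\]
The four roots are distinct because $d\ge2$. Hence $\ell$ is bounded in terms of $d$ and $k$.
\end{proof}

\subsection{Invariant polynomials}
For $k\ge2$ and $p\ge0$, let $\mathscr P_k^p$ consist of the real $SO(d+1)$-invariant homogeneous polynomials $G$ of degree $k$, defined on finite sums of $\R^2$-valued harmonics of degrees at least two, whose symmetric $k$-linear form satisfies
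\begin{equation}\label{Pkp}
|G(v_1,\dots,v_k)|\le C(\max_j\ell_j)^p\prod_j\|v_j\|,\qquad v_j=\Pi_{\ell_j}v_j.
\end{equation}
The Poisson bracket is $\{G,G'\}=\langle\nabla G,\JJ\nabla G'\rangle$.

\begin{lemma}\label{lem:poly}
\textup{(i)} The left side of \eqref{Pkp} vanishes if one $\ell_j$ exceeds the sum of the others.

\textup{(ii)} $\{\mathscr P_k^p,\mathscr P_{k'}^{p'}\}\subset\mathscr P_{k+k'-2}^{p+p'+1}$.

\textup{(iii)} Elements of $\mathscr P_k^{2s+p}$ extend to bounded polynomials on $H^{s+p+1}$.
\end{lemma}
\begin{proof}
The complex harmonics of degree $\ell$ form an irreducible representation of $SO(d+1)$. The generator of rotations in a fixed plane acts on it with eigenvalues $\ii j$, $|j|\le\ell$, and $j=\ell$ occurs. For each of the two components of $v_1$, the form $G$ defines an equivariant map from this representation, with $\ell=\ell_1$, to the dual of the tensor product of the other spaces. If $\ell_1>\ell_2+\dots+\ell_k$, this map kills the eigenvector with $j=\ell_1$, so it is zero. This proves (i).

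In a bracket, the contracted degree is at most $k$ times the largest external degree, by (i). Applying the Cauchy--Schwarz inequality in each contracted degree gives (ii). By (i) the two largest degrees in \eqref{Pkp} are comparable. So $(\max\ell_j)^{2s+p}\lesssim\prod\ell_j^{s+p}$, and (iii) follows by summation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Put $k_*=2N+2$, and take $\ell_0\geq 2$ valid in Lemma~\ref{lem:arith} for all $k\le k_*$. By Lemma~\ref{lem:reduce}, the Taylor term $\cH_k$ of $\cH$ lies in $\mathscr P_k^{ks_0}$, and $\cH_2=\sum E_\ell$.

On complexified harmonics of degree $\ell$, the operator $\JJ Q_0$ has eigenvalues $\pm\ii\omega_\ell$. Its eigenprojections are uniformly bounded and commute with rotations. They split each $G\in\mathscr P_k^p$ into components labelled by $(\ell_j,\varsigma_j)_{j\le k}$. On such a component, $\{\cdot,E_\fm\}$ is multiplication by $\ii\sum_j\varsigma_j\fm(\ell_j)\omega_{\ell_j}$, and $\{\cdot,\cH_2\}$ is multiplication by $\ii\Theta$. Let $Z$ be the sum of the components with $\Theta=0$. By Lemma~\ref{lem:arith}(i), there is $\chi\in\mathscr P_k^{p+2^{k+1}}$ with $G+\{\chi,\cH_2\}=Z$. By Lemma~\ref{lem:arith}(ii) and the constancy of $\fm$ on $[2,\ell_0]$, we have $\{Z,E_\fm\}=0$ for $k\le k_*$.

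We now compute in the Poisson algebra of these polynomials, modulo degrees larger than $k_*$. For $\chi$ of degree at least three, $\{\chi,\cdot\}$ is a nilpotent derivation, so its exponential is an automorphism. Solving the above equation successively in degrees $3,\dots,k_*$ gives a product $\Phi$ of such exponentials with
\[
\Phi\cH=\cH_2+Z_3+\dots+Z_{k_*},\qquad\{Z_k,E_\fm\}=0.
\]
The construction of $\Phi$ involves neither $s$ nor $\fm$. Put
\[
\tilde E=\Phi^{-1}E_\fm=E_\fm+\tilde E_3+\dots+\tilde E_{k_*}.
\]
Then $\{\tilde E,\cH\}$ has no terms of degree at most $k_*$. Each $\tilde E_k$ is a finite sum of iterated brackets in which $E_\fm\in\mathscr P_2^{2s}$ occurs exactly once. So $\tilde E_k\in\mathscr P_k^{2s+p}$ for an integer $p=p(d,N)$, with bounds uniform in $\fm$.

Set $m=p+3$. By Lemma~\ref{lem:poly}(iii), $\tilde E$ is a bounded polynomial on $H^{s+m-2}$, and $|\tilde E-E_\fm|\le C_s\delta^3$. By Lemma~\ref{lem:reduce}, the function $v\mapsto d\tilde E(v)\,\JJ\nabla\cH(v)$ is smooth near $0\in H^{s+m}$. Its Taylor polynomial of degree $k_*$ vanishes. Hence $|\frac d{dt}\tilde E(v)|\le C_s\delta^{k_*+1}$, and the proposition follows.
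\end{proof}

\section{Averaging and the frequency barrier}

This section proves Proposition~\ref{prop:barrier}. Here all constants $C$ depend only on $d$ and $n$, and $C_n$ is chosen at the end, large compared with all of them.

We write $B\in\cO(j,k)$ if $B=B(t)$ satisfies
\[
\|B\|_{k,\rho}\le L^C\eta^j\qquad\text{for }\rho=1/(CL).
\]
For operators which are later differentiated in time, the same bound is understood for the time derivatives. The construction has a number of steps depending only on $n$, so the $C_n$ derivatives in \eqref{H1} suffice. By Lemma~\ref{lem:calc}, both indices add under products, and a commutator of scalar operators gains one order.

A matrix $B$ is \emph{Hamiltonian} if $\JJ B$ is symmetric, that is, if $B^*=\JJ B\JJ$. Such matrices form a Lie algebra. We use two classes:
\begin{itemize}
\item $\mathfrak h_j$ consists of the Hamiltonian $B\in\cO(j,2)$ whose $2\times2$ trace is in $\cO(j,1)$;
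\item $\mathfrak g_j$ consists of the Hamiltonian generators $A_1\Id+A_0$ with $A_1\in\cO(j,1)$ and $A_0\in\cO(j,0)$.
\end{itemize}
The trace of $[A_0,B]$ is a sum of scalar commutators. Consequently
\begin{equation}\label{gh}
[\mathfrak g_j,\mathfrak h_k]\subset\mathfrak h_{j+k},\qquad\pa_t\mathfrak g_j\subset\mathfrak h_j.
\end{equation}
The trace condition is what will make the first-order part of the generator scalar, as Lemma~\ref{lem:egorov} requires.

\subsection{The unperturbed operator}
Let $P(h)$ be the Taylor polynomial of degree $n+2$, at $h=0$, of
\[
\frac14\log\frac{1-(\nu^2+d)h^2}{1-\nu^2h^2},
\]
and put $\cM=\operatorname{diag}(e^{P(h)},e^{-P(h)})$. Then $\cM^{\pm1}-\Id\in\cO(0,-2)$, and $\cM\JJ Q\cM^{-1}=\JJ\cM^{-1}Q\cM^{-1}$ for any $Q$. The two diagonal entries of $\cM^{-1}Q_0\cM^{-1}$ are $\Lambda^2$ times entire functions of $h$ which agree to order $n+2$. Hence
\[
\cM\JJ Q_0\cM^{-1}=\cL_0+\cO(0,-n),\qquad\cL_0=\JJ(\Lambda^2+P_1(h))\in\mathfrak h_0,
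\]
for a real polynomial $P_1$.

By \eqref{H1} and Lemma~\ref{lem:band}, the differences $f_{\alpha\beta}(b,\bD\ulo)-f_{\alpha\beta}(b_0,0)$ and their time derivatives have $|\cdot|_{1/L}$ norm $O(\eta)$. So $\JJ(Q_b(\ulo)-Q_0)\in\cO(1,2)$ by \eqref{mult}. By \eqref{def_Q}, its trace has the form $\sum D_\alpha^*k_{\alpha\beta}D_\beta$ with $k_{\alpha\beta}=-k_{\beta\alpha}$, which is of order one. Therefore
\begin{equation}\label{start}
\cM\JJ Q_b(\ulo)\cM^{-1}=\cL_0+G+\cO(0,-n),\qquad G\in\mathfrak h_1.
\end{equation}

\subsection{The normal form}
We call an operator \emph{normal} here if it is skew-symmetric and commutes with every $\Pi_\ell$. For example, $\cL_0$ is normal.

\begin{lemma}\label{lem:homological}
For $G\in\mathfrak h_j$ there are $A\in\mathfrak g_j$ and a normal $Z$ such that
\[
\pa_tA+[A,\cL_0]+G-Z\in\cO(j,-n).
\]
\end{lemma}
\begin{proof}
Let $G\in\cO(j,k)$ be Hamiltonian, with $k\le2$, and with $G\in\mathfrak h_j$ if $k=2$. It suffices to find $A\in\mathfrak g_j$ and a normal $Z$ for which the displayed expression is Hamiltonian and lies in $\cO(j,k-1)$. The lemma then follows by repeating this step $n+2$ times.

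Write $G=G_c+G_a$ with $G_c=\frac12(G-\JJ G\JJ)$. Then $G_c$ is skew and commutes with $\JJ$, while $G_a$ is symmetric and anticommutes with $\JJ$. Put $A_a=-\frac12\JJ hG_ah$. This operator is symmetric and anticommutes with $\JJ$, so it is Hamiltonian. It has order $k-2$, and
\[
[A_a,\JJ\Lambda^2]=-\JJ(A_a\Lambda^2+\Lambda^2A_a)=-G_a-\JJ[\Lambda,[\Lambda,A_a]].
\]

The function $G_c(\tau)=e^{\ii\tau\Lambda}G_ce^{-\ii\tau\Lambda}$ is $2\pi$-periodic. Put
\[
Z=\frac1{2\pi}\int_0^{2\pi}G_c(\tau)\,d\tau,\qquad S=\frac1{2\pi}\int_0^{2\pi}(\tau-\pi)G_c(\tau)\,d\tau,\qquad A_c=-\frac\ii4\JJ(hS+Sh).
\]
These three operators are skew and commute with $\JJ$, so they are Hamiltonian, and $Z$ is normal. Integration by parts gives $\ii[\Lambda,S]=G_c-Z$. Thus $A_c$ has order $k-1$, and
\[
[A_c,\JJ\Lambda^2]=-\JJ[\Lambda^2,A_c]=-(G_c-Z)+\cO(j,k-1).
\]

If $k\le1$, then $A_c$ has order at most zero. If $k=2$, then $G_c=g_0\Id+g_1\JJ$ with scalar $g_0,g_1$, and $g_0=\frac12\operatorname{tr}G$ has order one. Because of the factor $\JJ$ in $A_c$, the term $g_1$ contributes a scalar operator of order one, and $g_0$ contributes a matrix of order zero. In both cases $A=A_a+A_c\in\mathfrak g_j$. The remaining terms $\pa_tA$ and $[A,\JJ P_1(h)]$ lie in $\cO(j,k-1)$.
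\end{proof}

\begin{lemma}\label{lem:NF}
There are $A\in\mathfrak g_1$ and a normal $Z(t)$ such that $U=e^A\cM$ satisfies
\[
\pa_tU\,U^{-1}+U\JJ Q_b(\ulo)U^{-1}=Z+\mathcal R,\qquad\mathcal R\in\cO(n,2)+\cO(0,-n).
\]
\end{lemma}
\begin{proof}
We seek $A=A^{(1)}+\dots+A^{(n-1)}$ with $A^{(j)}\in\mathfrak g_j$. Since $\eta\le L^{-C_n}$, Lemma~\ref{lem:egorov} applies to any such $A$. It shows that conjugation by $e^A$ preserves the remainder class in \eqref{start}. We expand $e^A(\cL_0+G)e^{-A}$ and
\[
\pa_t(e^A)e^{-A}=\int_0^1e^{\tau A}\pa_tA\,e^{-\tau A}d\tau
\]
to order $n$ by the same lemma. Counting $G$ with degree one and $A^{(j)}$ with degree $j$, their sum is
\[
\cL_0+\sum_{j=1}^{n-1}\big(\pa_tA^{(j)}+[A^{(j)},\cL_0]+G^{(j)}\big)+\cO(n,2).
\]
Here $G^{(1)}=G$. For $j\ge2$, $G^{(j)}$ is a finite real combination of iterated commutators of $A^{(1)},\dots,A^{(j-1)}$ with $\cL_0$, with $G$, or with one of $\pa_tA^{(1)},\dots,\pa_tA^{(j-1)}$. By \eqref{gh}, $G^{(j)}\in\mathfrak h_j$. We choose $A^{(j)}$ successively by Lemma~\ref{lem:homological}.
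\end{proof}

From now on $\rho=1/(CL)$ is a radius at which all the operators above obey their bounds. Taking $C_n$ large, we have $\sigma\le L^{-2}\le\rho/64$.

\subsection{Frequency localization}
The operator $U$ may move a frequency $K$ by an amount of order $\eta K$, which can be much larger than $1/\sigma$. Nevertheless, it preserves dyadic regions, and conjugation by $U$ preserves off-diagonal decay on the scale $1/\sigma$.

\begin{lemma}\label{lem:local}
Put $c_0=8c_1$.

\textup{(i)} For all $K>0$,
\[
\|\Pi_{\ge2K}U^{\pm1}\Pi_{\le K}\|+\|\Pi_{\le K}U^{\pm1}\Pi_{\ge2K}\|\le Ce^{-\rho K/8}.
\]

\textup{(ii)} The operator $\mathcal R'=U\JJ\big(Q_b(\ul)-Q_b(\ulo)\big)U^{-1}$ satisfies
\[
\|\mathcal R'_{\ell\ell'}\|\le L^C\sigma^{-1}\eta^n\lambda_\ell^2\,e^{-c_0\sigma|\ell-\ell'|}.
\]
\end{lemma}
\begin{proof}
(i) We may assume $K\ge1$. Since $\cM^{\pm1}$ are bounded and commute with $\Pi_\ell$, it suffices to treat $e^{\pm A}$. Take $\phi(\ell)=\pm\frac\rho4\min\{(\ell-K)_+,K\}$. The blocks of $A^\phi-A$ vanish unless $\min(\ell,\ell')<2K$. By Lemma~\ref{lem:words}(i) they are bounded by $L^C\eta\,\lambda_\ell e^{-\rho|\ell-\ell'|/4}$. Schur's test gives $\|A^\phi-A\|\le L^C\eta K\le\rho K/8$. As $A_1$ is skew, $\|(e^{\pm A})^\phi\|\le2e^{\rho K/8}$. The weight changes by $\rho K/4$ between $K$ and $2K$, which proves (i).

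(ii) We first conjugate a scalar function $g$. By Lemma~\ref{lem:egorov},
\[
\tilde x_\alpha:=e^Ax_\alpha e^{-A}=x_\alpha+B_\alpha,\qquad\|B_\alpha\|_\rho\le L^C\eta,
\]
after decreasing $\rho$ by a fixed factor. For a weight of slope $\gamma\le\rho/4$, Schur's test gives $\|B_\alpha^\phi-B_\alpha\|\le C\gamma\rho^{-2}L^C\eta\le\gamma$. Also $\|x_\alpha^\phi-x_\alpha\|\le4\gamma$. Hence
\[
\|(\xi\cdot\tilde x)^\phi-\xi\cdot\tilde x\|\le5\sqrt{d+1}\,\gamma|\xi|.
\]
The group $e^{\ii\tau\xi\cdot\tilde x}=e^Ae^{\ii\tau\xi\cdot x}e^{-A}$ is bounded by $4$. Duhamel's formula and Gronwall's inequality therefore give
\[
\|(e^{\ii\xi\cdot\tilde x})^\phi\|\le4\exp(20\sqrt{d+1}\,\gamma|\xi|).
\]
Take $\gamma=2c_0\sigma=\sigma/(20\sqrt{d+1})$ and integrate in $\xi$. We obtain
\begin{equation}\label{conj}
\|(e^Age^{-A})_{\ell\ell'}\|\le4|g|_\sigma e^{-2c_0\sigma|\ell-\ell'|}.
\end{equation}

By \eqref{H1} and Lemma~\ref{lem:band}, every entry $g$ of $f_{\alpha\beta}(b,\bD\ul)-f_{\alpha\beta}(b,\bD\ulo)$ satisfies $|g|_\sigma\le C\eta^n$. By \eqref{def_Q} and Lemma~\ref{lem:egorov}, $\mathcal R'$ is a finite sum of products $B(e^Age^{-A})B'$ with $B,B'\in\cO(0,1)$. The $(\ell,\ell')$ block of such a product is bounded by
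\[
L^C\eta^n\sum_{\ell_1,\ell_2}\lambda_\ell\lambda_{\ell_2}\,e^{-\rho|\ell-\ell_1|/2}e^{-2c_0\sigma|\ell_1-\ell_2|}e^{-\rho|\ell_2-\ell'|/2}.
\]
Now use $\lambda_{\ell_2}\le C\lambda_\ell(1+|\ell-\ell_1|)(1+|\ell_1-\ell_2|)$ and $(1+j)e^{-c_0\sigma j}\le C/\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
The function $W=Uw$ solves $\pa_tW=(Z+\mathcal R+\mathcal R')W+Ug$. The normal term $Z$ does not change $\|\Pi_\ell W\|$. Let $I=[K/4,4K']$ and
\[
a_\ell=\sup_t\|\Pi_\ell W\|,\qquad\bar a=\sup_t\|W\|,\qquad\beta=\|\Pi_{\ge K/4}W(0)\|+T\sup_t\|\Pi_{\ge K/4}Ug\|.
\]
We may assume $\bar a>0$. By Lemmas~\ref{lem:NF} and~\ref{lem:local}(ii), for $\ell\in I$,
\[
a_\ell\le\beta+\Xi\sum_{\ell'}e^{-c_0\sigma|\ell-\ell'|}a_{\ell'},\qquad\Xi=L^C\sigma^{-1}T(\eta^nK'^2+K^{-n}).
\]
By \eqref{H0}, with $C_n$ large, $\Xi\sum_{j\in\mathbb Z}e^{-c_0\sigma|j|/2}\le\frac12$.

We compare $a_\ell$ with
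\[
\bar a_\ell=\beta+\bar a\exp\big(-\tfrac12c_0\sigma\operatorname{dist}(\ell,\mathbb N\setminus I)\big).
\]
We have $a_\ell\le\bar a_\ell$ outside the finite set $I$, and $\bar a_{\ell'}\le\bar a_\ell e^{c_0\sigma|\ell-\ell'|/2}$ for all $\ell,\ell'$. So $\varkappa=\sup_\ell a_\ell/\bar a_\ell$ is finite and satisfies $\varkappa\le1+\varkappa/2$. Therefore
\[
a_\ell\le2\beta+2\bar a\,e^{-c_1\sigma K},\qquad K/2\le\ell\le2K'.
\]
Sum over these $\ell$. Lemma~\ref{lem:local}(i) bounds $\beta$ in terms of $w(0)$ and $g$, and bounds $\Pi_{[K,K']}w$ in terms of $\Pi_{[K/2,2K']}W$. The errors carry the factor $e^{-\rho K/64}\le e^{-c_1\sigma K}$. This proves the proposition.
\end{proof}

\section{Nonlinear estimates}

We return to the parameters of Section~\ref{sec:param}, and assume \eqref{BA1} and \eqref{BA2} on $[0,T']$. Constants may now depend on $d,\theta,R,N,s$. Define
\[
\mathcal T(K)=\sup_{0\le t\le T'}\|\Pi_{>K}u(t)\|_{H^{s_0}}.
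\]
Take $\ulo=\Pi_{\le L}u$ and $b=b(u)$. Differentiating \eqref{eq_u} in time gives
\[
\|\pa_t^ju\|_{H^{s_0}}+|\pa_t^j(b-b_0)|\le C\|u\|_{H^{s_0+2j}}\le C\ep^{7/8},\qquad j\le C_n.
\]
So the first condition in \eqref{H1} holds. By \eqref{BA1} and the choice of $s$,
\begin{equation}\label{base}
\mathcal T(K_0)\le\mathcal T(L)\le\ep^{2n}=e^{-\vartheta_0}.
\end{equation}

For $0\le j\le j_*$ we linearize at $\ul_j=\Pi_{\le K_j}u$:
\begin{equation}\label{lin}
\pa_tu=\JJ Q_b(\ul_j)u+g_j,\qquad g_j=X_b(u)-\JJ Q_b(\ul_j)u.
\end{equation}

\begin{lemma}\label{lem:step}
Let $0\le j\le j_*$, and assume $\mathcal T(K_i)\le e^{-\vartheta_i}$ for all $i\le j$. Then, on $[0,T']$,
\begin{gather}
|\bD(\ul_j-\ulo)|_{\sigma_j}\le\eta^n,\qquad|\bD\ul_j|_{\sigma_j}\le C\eta,\label{step1}\\
\|\Pi_{\ge K_{j+1}/8}\,g_j\|_{H^1}\le CK_*^3e^{-2\vartheta_j},\label{step2}\\
\|\Pi_{[K_{j+1},K_*]}u\|_{H^{s_0}}\le\ep^{-n/16}e^{-2\vartheta_j}.\label{step3}
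\end{gather}
\end{lemma}
\begin{proof}
Split $\ul_j-\ulo$ into the bands $(L,K_0]$ and $(K_i,K_{i+1}]$, $i<j$. We have $\sigma_jK_0\le\vartheta_0/4$ and $\sigma_jK_{i+1}\le\vartheta_{i+1}/4=3\vartheta_i/8$. Lemma~\ref{lem:band} and \eqref{base} then give
\[
|\bD(\ul_j-\ulo)|_{\sigma_j}\le C\sum_{i\ge0}e^{-\vartheta_i/2}\le C\ep^n\le\eta^n.
\]
Since $\sigma_jL\le1$, also $|\bD\ulo|_{\sigma_j}\le C\eta$. This proves \eqref{step1}.

Write $g_j=g'+g''$, where
\[
g'=X_b(\ul_j)-\JJ Q_b(\ul_j)\ul_j,\qquad g''=X_b(u)-X_b(\ul_j)-\JJ Q_b(\ul_j)(u-\ul_j).
\]
Taylor's formula gives $\|g''\|_{H^1}\le C\,\mathcal T(K_j)^2\le Ce^{-2\vartheta_j}$. By \eqref{step1}, $g'$ is a sum of terms $D_\alpha^*G_\alpha$ with $|G_\alpha|_{\sigma_j}\le C$. So \eqref{mult} gives
\[
\|\Pi_{\ge K}g'\|_{H^1}\le C\sigma_j^{-3}e^{-\sigma_jK/12}.
\]
For $K=K_{j+1}/8$ we have $\sigma_jK/12=\Gamma\vartheta_j/384\ge2\vartheta_j$. This proves \eqref{step2}.

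We apply Proposition~\ref{prop:barrier} to \eqref{lin}, with $\sigma=\sigma_j$, $K=K_{j+1}$ and $K'=K_*$. We have $L^{C_n}\le\ep^{-1/2}=\eta^{-1}$. The left side of \eqref{H0} is at most
\[
\ep^{-1/2-N}K_*^2\big(\ep^{n/2}K_*^2+\ep^{n/(16m)}\big)\le1,
\]
by the choice of $n$. The data are controlled by \eqref{data2}, and the source by \eqref{step2}. Finally $\|u\|+\|g_j\|\le C$ and $c_1\sigma_jK_{j+1}=c_1\Gamma\vartheta_j/4\ge2\vartheta_j$. We obtain
\[
\|\Pi_{[K_{j+1},K_*]}u\|_{H^{s_0}}\le C\ep^{-N}K_*^{s_0+4}e^{-2\vartheta_j},
\]
which implies \eqref{step3}.
\end{proof}

\begin{proposition}\label{prop:tail}
For $0\le j\le j_*$ we have $\mathcal T(K_j)\le e^{-\vartheta_j}$.
\end{proposition}
\begin{proof}
The case $j=0$ is \eqref{base}. If the claim holds up to $j<j_*$, then \eqref{step3} and \eqref{BA2} give
\[
\mathcal T(K_{j+1})\le\ep^{-n/16}e^{-2\vartheta_j}+\tfrac12e^{-\vartheta_{j_*}}\le e^{-\vartheta_{j+1}}.
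\]
Here we used $\vartheta_{j+1}=\frac32\vartheta_j$ and $e^{-\vartheta_j/2}\le\ep^n$.
\end{proof}

Lemma~\ref{lem:step} now also applies with $j=j_*$. It shows that the band just below $K_*$ is much smaller than the bound assumed in \eqref{BA2}. We use this to control everything above $K_*$.

\begin{proposition}\label{prop:far}
On $[0,T']$ we have $\|\Pi_{>K_*}u\|_{H^{s+m}}\le\frac14e^{-\vartheta_{j_*}}$.
\end{proposition}
\begin{proof}
Write $\vartheta,\sigma,g$ for $\vartheta_{j_*},\sigma_{j_*},g_{j_*}$, and put $Q=Q_b(\ul_{j_*})$. By \eqref{lin}, the function $w=\Pi_{>K_*}u$ solves
\[
\pa_tw=\Pi_{>K_*}\JJ Qw+G,\qquad G=\Pi_{>K_*}\big(\JJ Q\,\Pi_{<K_*/2}u+\JJ Q\,\Pi_{[K_*/2,K_*]}u+g\big).
\]
By \eqref{step1} and \eqref{mult}, $\|Q_{\ell\ell'}\|\le C\lambda_\ell\lambda_{\ell'}e^{-\sigma|\ell-\ell'|/6}$. So the first term of $G$ has $H^1$ norm at most $\ep^{-C}e^{-\sigma K_*/24}$, and $\sigma K_*/24=\Gamma\vartheta/48\ge2\vartheta$. The other two terms are controlled by \eqref{step3} and \eqref{step2}, since $K_*/2=K_{j_*+1}$. Thus $\|G\|_{H^1}\le\ep^{-C}e^{-2\vartheta}$.

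The coefficients of $Q$ are uniformly close to those of $Q_0$ and have bounded time derivatives. Lemma~\ref{lem:H1} and \eqref{data2} therefore give $\|w\|_{H^1}\le e^{CT}e^{-2\vartheta}$. Interpolating with \eqref{crude},
\[
\|w\|_{H^{s+m}}\le\|w\|^{3/4}\|w\|_{H^{4(s+m)}}^{1/4}\le e^{CT}e^{-3\vartheta/2}.
\]
Since $\vartheta\ge\ep^{-N-1}=T/\ep$, this is at most $\frac14e^{-\vartheta}$ for small $\ep$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Closing the bootstrap argument}
Proposition~\ref{prop:far} improves \eqref{BA2}. To improve \eqref{BA1}, fix $j$, independent of $\ep$, with $2n(3/2)^j\ge N_*(s+m)+1$. For small $\ep$ we have $j\le j_*$. We split $u$ at the frequencies $K_j$ and $K_*$, and use \eqref{BA1}, Proposition~\ref{prop:tail} and \eqref{BA2} on the three parts. This gives
\[
\|u\|_{H^{s+m}}\le CK_j^m\ep^{7/8}+CK_*^{s+m}e^{-\vartheta_j}+e^{-\vartheta_{j_*}}\le C\ep^{13/16}\le\ep^{3/4}.
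\]
Apply Proposition~\ref{prop:energy} with $\delta=\ep^{3/4}$, with $\fm(\ell)=1$ for $\ell\le\ell_0$, and with $\fm(\ell)=\lambda_\ell^{2s-2}$ for $\ell>\ell_0$. Then $E_\fm$ is comparable to $\|v\|_{H^s}^2$, so
\[
\|v(t)\|_{H^s}^2\le C\ep^2+C\ep^{9/4}+C\ep^{-N}\ep^{3(2N+3)/4}\le C\ep^2.
\]
By Lemma~\ref{lem:reduce}, $\|u(t)\|_{H^s}\le C\ep$ and $|\dot c-b_0|\le C\ep^2$. This improves \eqref{BA1}. By continuity the solution exists and obeys these bounds on $[0,\ep^{-N}]$. Since $s$ may be taken arbitrarily large, \eqref{main1} holds for every $s$.

For \eqref{main2} we may assume $s\ge s_0$. Fix $t$, and let $\fm(\ell)=0$ for $\ell\le\ell_0$. For $\ell>\ell_0$ let $\fm(\ell)=\pm\ell^{2s}$, with the sign of $E_\ell(t)-E_\ell(0)$. Apply Proposition~\ref{prop:energy} with $s+1$ in place of $s$ and with $\delta=C\ep$, which \eqref{main1} allows. This gives \eqref{main2}. In view of Remark~\ref{rem:data}, Theorem~\ref{thm:main} is proved. \qed

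\subsection{Instability of the other translators}\label{sec:unstable}
We prove Theorem~\ref{thm:unstable} by Grenier's method \cite{Gre00}. In this subsection $\Delta$, integrals and Sobolev norms refer to the metric of $F_*$.

Suppose $J\bH=b^\perp$. Then $b\ne0$, since there is no closed minimal submanifold of $\R^{d+2}$. Also $\Delta(F_*\cdot b)=\langle\bH,J\bH\rangle=0$, so $F_*$ lies in a hyperplane orthogonal to $b$. We may assume $b=He$ with $H>0$. Then $\mathbf n=Je$ is a unit normal within the hyperplane and $\bH=-H\mathbf n$. So $F_*$ has constant mean curvature, and in particular it is real analytic. Conversely, any such hypersurface is a translator.

Write nearby solutions as $F=F_*+tb+\varphi\mathbf n+ze$, and put
\[
q=\int_0^\varphi\det(\Id+\tau\,d\mathbf n)\,d\tau,\qquad u=(q,z).
\]
As in Section~2, the flow is $\pa_tu=X(u)=\JJ\nabla(\mathcal A-H\int q)$, with $X(0)=0$. Its linearization is $\JJ Q(u)$ with $Q(u)$ symmetric. By the second variation formula,
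\[
Q(0)=\operatorname{diag}(\mathcal S,-\Delta),\qquad\mathcal S=-\Delta-|\II|^2.
\]

Barbosa and do Carmo \cite{BdC84} proved that, unless $F_*$ is a round sphere, some function $q$ of mean zero satisfies $\langle\mathcal Sq,q\rangle<0$. Hence the self-adjoint elliptic operator $B=(-\Delta)^{1/2}\mathcal S(-\Delta)^{1/2}$ has a negative lowest eigenvalue $-\kappa^2$. Let $\psi$ be an eigenfunction, and put
\[
q_1=(-\Delta)^{1/2}\psi,\qquad z_1=\kappa^{-1}\mathcal Sq_1,\qquad u_1=(q_1,z_1).
\]
Then $\JJ Q(0)u_1=\kappa u_1$. For $j\ge2$, the operator $j\kappa-\JJ Q(0)$ is elliptic of index zero. It is injective, since a nonzero element of its kernel would make $-j^2\kappa^2$ an eigenvalue of $B$. We can therefore solve recursively for $u_2,\dots,u_n$ so that
\[
u^{\mathrm{app}}=\sum_{j=1}^n\tau^ju_j,\quad\tau=\ep e^{\kappa t},\qquad\text{satisfies}\qquad\|\pa_tu^{\mathrm{app}}-X(u^{\mathrm{app}})\|_{H^1}\le C\tau^{n+1}
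\]
for small $\tau$. The $u_j$ are real analytic by elliptic regularity. We take $u^{\mathrm{app}}(0)$ as the initial datum $F_0^\ep$.

Let $\mathcal N(u)$ denote $\nabla^\perp\bH$, written in a normal frame depending smoothly on $(u,\nabla u)$. It defines a smooth map $H^{s_0}\to H^{d+1}$ near $0$, with $\mathcal N(0)=0$. Its differential $\mathcal D$ at $0$ is a third-order operator with injective principal symbol. So there is $\delta_1>0$ such that
\begin{equation}\label{ell}
\|u\|_{H^{s_0}}\le C\big(\|\mathcal N(u)\|_{H^{d+1}}+\|u\|\big)\qquad\text{if }\|u\|_{H^{s_0}}\le\delta_1.
\end{equation}
Moreover $\mathcal Du_1\ne0$. Indeed, $\langle\nabla^\perp\bH,\bH\rangle=\frac12\nabla|\bH|^2$ has linearization $H\nabla\mathcal Sq_1=H\kappa\nabla z_1$ in the direction $u_1$, and $\Delta z_1=\kappa q_1\ne0$.

Let $\delta>0$ be small, and let $t_\ep$ be the first time at which $\tau=\delta$ or $\|u\|_{H^{s_0}}=\delta_1$. For $\delta_1$ small the solution is smooth up to $t_\ep$, and $t_\ep\le\kappa^{-1}\log(1/\ep)$. The difference $w=u-u^{\mathrm{app}}$ solves
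\[
\pa_tw=\JJ\bar Qw+O_{H^1}(\tau^{n+1}),\qquad w(0)=0,\qquad\bar Q=\int_0^1Q(u^{\mathrm{app}}+\varsigma w)\,d\varsigma.
\]
If $\delta$ is small in terms of $n$, Lemma~\ref{lem:H1} applies with a constant $C_0$ independent of $n$. Fix $n\ge2$ with $(n+1)\kappa>C_0$. Then $\|w\|_{H^1}\le C\tau^{n+1}$, and so $u=\tau u_1+O_{H^1}(\tau^2)$ on $[0,t_\ep]$.

Suppose that $\|\mathcal N(u(t_\ep))\|_{H^{d+1}}\le\delta^2$. By \eqref{ell}, $\|u(t_\ep)\|_{H^{s_0}}\le C\delta<\delta_1$, so $\tau=\delta$ at $t_\ep$. But then $\mathcal N(u(t_\ep))=\delta\,\mathcal Du_1+O(\delta^2)$ in $H^{-2}$. For $\delta$ small, independently of $\ep$, this is a contradiction. Hence $\|\nabla^\perp\bH(t_\ep)\|_{H^{d+1}}\ge c\delta^2$, and Theorem~\ref{thm:unstable} is proved. \qed

\end{document}
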